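\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title{Proportional Volume Sampling and Resistance Sparsifiers of Optimal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study resistance sparsification, a problem posed by Dinitz, Krauthgamer and Wagner. The input is a weighted graph on $n$ vertices, and we want a reweighted subgraph with few edges that preserves the effective resistance of every pair of vertices up to a factor $1\pm\epsilon$. Earlier work gives $O(n/\epsilon^2)$ edges, or $n/\epsilon$ edges times a power of $\log n$. We show that $O(n/\epsilon)$ edges always suffice, and that this is optimal up to a constant factor for every $\epsilon\ge 1/n$. The sparsifier also preserves all weighted degrees, is a $(1\pm\sqrt\epsilon)$-spectral approximation, and can be found in randomized polynomial time.

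The proof rests on a structural theorem: every effective resistance metric has a padded decomposition whose parameter is an absolute constant. We derive it from proportional volume sampling, which Nikolov, Singh and Tantipongpipat introduced for $A$-optimal design. We apply their distribution to the choice of vertices to be grounded, with a hard-core measure given by a convex program. We also obtain graphical spectral sketches with $O(n/\epsilon)$ edges.
\end{abstract}

\section{Introduction}

A large graph can often be replaced by a sparse one that answers the same questions approximately. How sparse the replacement can be depends on the questions. To preserve the whole Laplacian quadratic form up to $1\pm\epsilon$, a total of $O(n/\epsilon^2)$ edges is enough~\cite{BSS}, and this order is needed even for cuts~\cite{ACKQWZ}. In this work, we determine how many edges are needed to preserve \emph{effective resistances}. These govern commute times of random walks and marginals of random spanning trees. They are also the variances of the estimated pairwise contrasts in an experiment that measures differences along the edges.

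Let $G=(V,E,w)$ be a connected graph with $n\ge2$ vertices and positive edge weights. We write $\chi_u$ for the indicator vector of a vertex $u$, and $L=L_G=\sum_{e=ab}w_e(\chi_a-\chi_b)(\chi_a-\chi_b)^\top$ for the Laplacian. The effective resistance
\[
R(u,v)=R_G(u,v)=(\chi_u-\chi_v)^\top L^{+}(\chi_u-\chi_v)
\]
is a metric on $V$, and we let $B(u,\rho)=\{v:R(u,v)\le\rho\}$. An \emph{$\epsilon$-resistance sparsifier} of $G$ is a reweighted subgraph $H$ such that
\[
(1-\epsilon)R_G(u,v)\le R_H(u,v)\le(1+\epsilon)R_G(u,v)\qquad\text{for all }u,v\in V.
\]
Disconnected graphs can be treated one component at a time.

Dinitz, Krauthgamer and Wagner~\cite{DKW} introduced this notion and asked how small $H$ can be. Chu et al.~\cite{CGPSSW} proved their conjecture that $n\,\mathrm{polylog}(n)/\epsilon$ edges suffice, and later work reduced the logarithmic overhead~\cite{JSSTZ,LWZ}. To the best of our knowledge, the correct order of magnitude has remained open. In particular, for fixed $\epsilon$ and large $n$, none of these bounds improves on spectral sparsification.

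\subsection{Our Contributions and Results}

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|c|}\hline
Problem & Our result & Previous work\\\hline
Edges in a resistance sparsifier & $O(n/\epsilon)$\textsuperscript{$*$} &
\begin{tabular}{@{}c@{}}$O(n/\epsilon^2)$~\cite{BSS}\\ $n\,\mathrm{polylog}(n)/\epsilon$~\cite{CGPSSW,JSSTZ,LWZ}\end{tabular}\\\hline
Padding parameter of a resistance metric & $O(1)$ & $O(\log n)$, as for all metrics~\cite{Bartal}\\\hline
\end{tabular}
\end{center}
\caption{Our bounds and the earlier bounds known to us. \textsuperscript{$*$}Tight by Theorem~\ref{thm:lower}.}
\end{table}

Our main contribution is the following theorem. We have not tried to optimize any constants.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $0<\epsilon<1$, every connected weighted graph $G$ on $n$ vertices has an $\epsilon$-resistance sparsifier $H$ with at most $Cn/\epsilon$ edges. Moreover, $H$ has the same weighted degrees as $G$, and
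$(1-\sqrt\epsilon)L_G\preceq L_H\preceq(1+\sqrt\epsilon)L_G$.
\end{theorem}

Since $H$ and $G$ have the same total weight, all commute times are preserved up to $1\pm\epsilon$ as well.

A similar gap between $1/\epsilon$ and $1/\epsilon^2$ appears in the work of Nikolov, Singh and Tantipongpipat~\cite{NST} on experimental design in dimension $d$. There, about $d/\epsilon$ vectors control the trace of an inverse matrix, while its norm needs $d/\epsilon^2$. Our task is to control $\binom n2$ separate quadratic forms of the inverse, each from both sides. Our first step replaces these pairs by a much smaller set.

\begin{definition}
A set $P$ of pairs of distinct vertices is a \emph{skeleton} of $G$ if every two distinct vertices $u,v$ are joined by a walk $u=p_0,p_1,\dots,p_\ell=v$ whose steps belong to $P$ and satisfy
\[
\sum_{i=1}^{\ell}R(p_{i-1},p_i)^{1/4}\le32\,R(u,v)^{1/4}.
\]
The pairs in $P$ need not be edges of $G$.
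\end{definition}

\begin{theorem}\label{thm:reduction}
Suppose that every connected weighted graph on $n$ vertices has a skeleton with at most $\beta n$ pairs. Then the conclusion of Theorem~\ref{thm:main} holds with a constant $C$ that depends only on $\beta$.
\end{theorem}

Theorem~\ref{thm:reduction} is proved in Section~\ref{sec:reduction}. A skeleton is in particular a spanner of constant stretch, and general metrics have no such spanners of linear size. The next theorem shows that resistance metrics do.

\begin{theorem}\label{thm:padded}
For every connected weighted graph $G$ and every $D>0$, there is a random partition of $V$ into parts of $R_G$-diameter at most $D$ such that, for all $u\in V$ and $\rho>0$,
\[
\Pr[B(u,\rho)\text{ is not contained in one part}]\le 504\,\rho/D .
\]
Moreover, $G$ has a skeleton with at most $17n$ pairs.
\end{theorem}

Theorems~\ref{thm:reduction} and~\ref{thm:padded} together give Theorem~\ref{thm:main}.

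We prove Theorem~\ref{thm:padded} in Section~\ref{sec:padded} using the key idea of~\cite{NST}. Proportional volume sampling weights a set $S$ by a squared volume times a base measure, here the hard-core measure $\lambda^S=\prod_{s\in S}\lambda_s$. The volume cancels the denominator in Cramer's rule, so the expected inverse has a closed form. The parameter $\lambda$ can then be chosen by a convex program. We let $S$ be a set of vertices to be grounded. Within one distance layer around a root, the convex program makes the expected Green function assign to each vertex a distribution on nearby centers. This distribution changes only by a small \emph{factor} between nearby vertices, which is what padding requires.

\paragraph{Spectral Sketches.}
A random sparsifier of the same size also approximates any one fixed value of the quadratic form to within $O(\epsilon)$. The proof appears in Section~\ref{sec:sketch}.

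\begin{theorem}\label{thm:sketch}
There is a distribution on graphs $H$ satisfying the conclusion of Theorem~\ref{thm:main} such that
$\E\,(\phi^\top L_H\phi-\phi^\top L_G\phi)^2\le\epsilon^2(\phi^\top L_G\phi)^2$ for every $\phi\in\R^V$.
\end{theorem}

\paragraph{Lower Bound.}
The complete graph, already considered for this purpose in~\cite{DKW}, shows that Theorem~\ref{thm:main} is tight. We give a short proof in Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
Let $0<\epsilon<1$. In an $\epsilon$-resistance sparsifier of the unweighted complete graph $K_n$, every vertex has at least $\min\{n-1,\frac1{4\epsilon}\}$ neighbors. Hence the worst-case size of an $\epsilon$-resistance sparsifier is $\Theta(\min\{n^2,n/\epsilon\})$.
\end{theorem}

\paragraph{Computational Issues.}
The skeleton is used only in the analysis. Our algorithm makes $O(\log n)$ calls to the partial coloring algorithm of Reis and Rothvoss~\cite{RR23}. Each call is on a convex set given by $O(n^2)$ linear inequalities and one operator norm bound. So the graph in Theorem~\ref{thm:main} is found in randomized polynomial time, where we do not track numerical precision. Theorem~\ref{thm:sketch} is only an existence statement.

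\subsection{Related Work}

Dinitz et al.~\cite{DKW} constructed resistance sparsifiers with $\widetilde O(n/\epsilon)$ edges for dense regular expanders. Sketches of the Laplacian that are accurate for each fixed query were introduced by Andoni et al.~\cite{ACKQWZ}, and Jambulapati and Sidford~\cite{JS} achieved size $\widetilde O(n/\epsilon)$. Chu et al.~\cite{CGPSSW} showed that such sketches can be graphs. Their guarantee holds with high probability, whereas Theorem~\ref{thm:sketch} bounds the mean squared error. We use their observation that a spectral error of $\sqrt\epsilon$ is enough to control the second-order change of a resistance.

Sparsification by repeated partial coloring is due to Reis and Rothvoss~\cite{RR20}. Jambulapati, Reis and Tian~\cite{JRT} bounded the Gaussian measure of the relevant operator norm ball and obtained degree-preserving sparsifiers. Lau, Wang and Zhou~\cite{LWZ} and Jambulapati et al.~\cite{JSSTZ} developed related methods for sketches and resistances, and these are the works closest to ours. We keep this framework. What we add is the measure bound for the resistance constraints, in Lemmas~\ref{lem:smallball} and~\ref{lem:res}, and the structural Theorem~\ref{thm:padded}. Lemma~\ref{lem:smallball} follows the usual chaining method for small ball estimates~\cite{Talagrand}, with harmonic interpolation in place of nets.

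Alev, Anari, Lau and Oveis Gharan~\cite{AALO} showed how to cut a small fraction of the edge weight so that every piece has small resistance diameter. They measure the diameter inside each piece. We measure it in $G$, but we protect every ball at any prescribed scale, so neither statement implies the other.

The distribution in Section~\ref{sec:padded} is also the law of the roots of a random spanning forest~\cite{AG}, and the formula for its expected inverse is a form of the matrix-forest theorem~\cite{CS}. Our construction further uses random distance layers~\cite{KPR}, exponential clocks~\cite{BNS}, sparse covers~\cite{AP} and net trees~\cite{HM}.

\section{Sparsification via Skeletons}\label{sec:reduction}

In this section, we prove Theorem~\ref{thm:reduction}. We write $\gamma$ for the standard Gaussian measure, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the operator norm. We rely on three published theorems.

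\begin{theorem}[Gaussian correlation inequality~\cite{Royen,LM}]\label{thm:gci}
If $K,K'\subseteq\R^N$ are closed, convex and symmetric about the origin, then $\gamma(K\cap K')\ge\gamma(K)\gamma(K')$.
\end{theorem}

By induction and continuity of measure, the inequality extends to countable intersections.

\begin{theorem}[Kyng, Luh and Song~\cite{KLS}]\label{thm:kls}
Let $v_1,\dots,v_N$ be vectors with $\|\sum_iv_iv_i^\top\|\le1$ and $|v_i|^2\le\eta$ for all $i$. For every $t\in[0,1]^N$ there is $s\in\{0,1\}^N$ with $\|\sum_i(t_i-s_i)v_iv_i^\top\|\le2\sqrt\eta$.
\end{theorem}

\begin{theorem}[Reis and Rothvoss~\cite{RR23}]\label{thm:rr}
For every $\alpha>0$ there is $C_1=C_1(\alpha)\ge1$ with the following property. Let $K\subseteq\R^N$ be a closed symmetric convex set with $\gamma(K)\ge e^{-\alpha N}$, and let $W$ be a subspace of dimension at least $N/2$. Then some $x\in C_1K\cap W\cap[-1,1]^N$ has at least $N/4$ coordinates in $\{-1,1\}$. Given a separation oracle for $K$, such an $x$ can be found in randomized polynomial time.
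\end{theorem}

\subsection{Electrical Networks}

Let $z_u=(L^{+})^{1/2}\chi_u\in\one^\perp$, so that $R(u,v)=|z_u-z_v|^2$. For $T\subseteq V$, let $L[T]$ be the principal submatrix indexed by $T$. For nonempty $S\subseteq V$, let $\Gamma_S$ be the inverse of $L[V\setminus S]$, extended by zeros to a $V\times V$ matrix. This is the Green function of the network with $S$ grounded.

We recall two standard facts (see~\cite[Chapter 2]{LP}). The maximum principle gives $0\le\Gamma_S(u,v)\le\Gamma_S(u,u)$. Also, $\Gamma_S(u,u)+\Gamma_S(v,v)-2\Gamma_S(u,v)$ is the resistance between $u$ and $v$ after $S$ is contracted, so it is at most $R(u,v)$. Combining these, and using $\Gamma_S(u,v)\le\Gamma_S(v,v)$, we get
\begin{equation}\label{eq:green}
0\le\Gamma_S(u,v)\le\Gamma_S(u,u)\le\Gamma_S(u,v)+R(u,v).
\end{equation}
Next, $R(a,\cdot)-R(b,\cdot)$ differs from $2L^+(\chi_b-\chi_a)$ by a constant function. Therefore
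\begin{equation}\label{eq:harmonic}
L\bigl(R(a,\cdot)-R(b,\cdot)\bigr)=2(\chi_b-\chi_a).
\end{equation}
We also need a classical property of the points $z_u$ (see~\cite{Fiedler}).

\begin{lemma}\label{lem:convex}
Let $S\subseteq V$ be nonempty and $u\in V$. The orthogonal projection of $z_u$ onto the affine hull of $\{z_s:s\in S\}$ lies in the convex hull of these points.
\end{lemma}
\begin{proof}
We may assume $u\notin S$. The vector $\phi=\Gamma_S\chi_u$ is nonnegative and vanishes on $S$. So $L\phi=\chi_u-h$, where $h$ is nonnegative and supported on $S$. Since $L\phi\perp\one$, the entries of $h$ sum to $1$. Now $z_u-\sum_sh(s)z_s=L^{1/2}\phi$. For $s,s'\in S$, the inner product of this vector with $z_s-z_{s'}$ is $\phi(s)-\phi(s')=0$.
\end{proof}

\subsection{A Small Ball Estimate}

The following bound does not depend on the number of vertices in the ball. A union bound at this point would cost a factor that grows with $n$.

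\begin{lemma}\label{lem:smallball}
There is an absolute constant $C_0$ such that the following holds. Let $a\in V$ and $\rho>0$, and let $\xi$ be a centered Gaussian vector in $\one^\perp$ with $\E|\xi|^2\le\tau$. Then
\[
\Pr\bigl[\,|\langle\xi,z_u-z_a\rangle|\le\sqrt\rho\ \text{ for all }u\in B(a,\rho)\bigr]\ge e^{-C_0\tau}.
\]
\end{lemma}
\begin{proof}
Let $\Sigma$ be the covariance matrix of $\xi$, and assume first that $\Sigma\preceq I$. For $u\in B(a,\rho)$ put $y_u=(z_u-z_a)/\sqrt\rho$, so $|y_u|\le1$.

We build sets $\emptyset=S_0\subseteq S_1\subseteq\dots\subseteq B(a,\rho)$ such that the orthogonal projection $\Pi_\ell$ onto the span of $\{y_s:s\in S_\ell\}$ satisfies
\begin{equation}\label{eq:residual}
|\Sigma^{1/2}(I-\Pi_\ell)y_u|\le4^{-\ell}\qquad\text{for all }u\in B(a,\rho).
\end{equation}
This holds for $\ell=0$. To get $S_\ell$, start from $S_{\ell-1}$ and add vertices that violate \eqref{eq:residual}, one at a time, until none is left. The residuals of the added vectors, each taken when its vertex is added, are mutually orthogonal and have length at most $1$. Normalizing them gives $|S_\ell|$ orthonormal vectors $q$, each with $q^\top\Sigma q>16^{-\ell}$. Since $\tr\Sigma\le\tau$, we have $|S_\ell|\le16^\ell\tau$.

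Consider the events
\begin{equation}\label{eq:slabs}
|\langle\xi,(I-\Pi_{\ell-1})y_s\rangle|\le2^{-\ell},\qquad \ell\ge1,\ s\in S_\ell .
\end{equation}
By \eqref{eq:residual}, an event at level $\ell$ has probability at least $\pi_\ell=\Pr[|N(0,1)|\le2^{\ell-2}]$. By Theorem~\ref{thm:gci}, all of the events hold with probability at least $e^{-c\tau}$, where
$c=\sum_{\ell\ge1}16^\ell\log(1/\pi_\ell)<\infty$.

Suppose that they all hold, and fix $u\in B(a,\rho)$. Lemma~\ref{lem:convex}, applied to $S_\ell\cup\{a\}$, gives $\Pi_\ell y_u=\sum_{s\in S_\ell}h(s)y_s$ with $h\ge0$ and $\sum_sh(s)\le1$. Therefore
\[
(\Pi_\ell-\Pi_{\ell-1})y_u=(I-\Pi_{\ell-1})\Pi_\ell y_u=\sum_{s\in S_\ell}h(s)(I-\Pi_{\ell-1})y_s ,
\]
and $|\langle\xi,(\Pi_\ell-\Pi_{\ell-1})y_u\rangle|\le2^{-\ell}$ by \eqref{eq:slabs}. The sets $S_\ell$ eventually stop growing, and \eqref{eq:residual} then forces $\langle\xi,(I-\Pi_\ell)y_u\rangle=0$ almost surely. Summing over $\ell$ gives $|\langle\xi,y_u\rangle|\le1$.

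For general $\Sigma$, with eigenvalues $\sigma_i$, let $\xi'$ be the Gaussian vector obtained by replacing each $\sigma_i$ with $\min\{\sigma_i,1\}$. For $\sigma>1$, the centered Gaussian density of variance $\sigma$ is pointwise at least $\sigma^{-1/2}\ge e^{-\sigma/2}$ times the standard one. So $\Pr[\xi\in U]\ge e^{-\tau/2}\Pr[\xi'\in U]$ for every Borel set $U$. The lemma follows with $C_0=c+\frac12$.
\end{proof}

\subsection{One Round of Sparsification}

Suppose that $G$ has $m$ edges. For $e=ab$ let $v_e=\sqrt{w_e}(z_a-z_b)$. Then $\sum_ev_ev_e^\top$ is the identity on $\one^\perp$, and $\sum_e|v_e|^2=n-1$. Define
\[
\eta=\frac{2n}m,\qquad F=\{e:|v_e|^2\le\eta\},\qquad \Delta(x)=\sum_{e\in F}x_ev_ev_e^\top\quad(x\in\R^F).
\]
By Markov's inequality, $|F|\ge m/2$. We use two closed symmetric convex subsets of $\R^F$:
\begin{align*}
K_{\mathrm{res}}&=\{x:\ |(z_u-z_v)^\top\Delta(x)(z_u-z_v)|\le2^{23}\eta R(u,v)\text{ for all }u,v\},\\
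K_{\mathrm{op}}&=\{x:\ \|\Delta(x)\|\le2\sqrt\eta\}.
\end{align*}

\begin{lemma}\label{lem:res}
If $G$ has a skeleton $P$ with at most $\beta n$ pairs, then $\gamma(K_{\mathrm{res}})\ge e^{-C_0\beta m}$.
\end{lemma}
\begin{proof}
Orient each pair $f\in P$ as $(a,b)$, and write $R_f=R(a,b)$. For each integer $j\ge0$, let $K_{f,j}$ be the set of $x\in\R^F$ such that
\[
|(z_a-z_b)^\top\Delta(x)(z_u-z_a)|\le\eta\,2^{3j/2}R_f\qquad\text{for all }u\in B(a,4^jR_f).
\]
If $g$ is a standard Gaussian vector in $\R^F$, then for every $y\in\one^\perp$,
\[
\E|\Delta(g)y|^2=\sum_{e\in F}|v_e|^2\langle v_e,y\rangle^2\le\eta|y|^2 .
\]
So the Gaussian vector $\xi=\Delta(g)(z_a-z_b)/(\eta\,2^{j/2}\sqrt{R_f})$ has $\E|\xi|^2\le2^{-j}/\eta$. Lemma~\ref{lem:smallball} with $\rho=4^jR_f$ gives $\gamma(K_{f,j})\ge\exp(-C_02^{-j}/\eta)$. By Theorem~\ref{thm:gci},
\[
\gamma\Bigl(\bigcap_{f,j}K_{f,j}\Bigr)\ge\exp(-2C_0\beta n/\eta)=e^{-C_0\beta m}.
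\]

It remains to show that every $x$ in this intersection lies in $K_{\mathrm{res}}$. Fix $u\ne v$, write $R=R(u,v)$, and take the walk from $u$ to $v$ given by the skeleton. Its total length is $\sum_fR_f\le(\sum_fR_f^{1/4})^4\le2^{20}R$.

For a step $f=(a,b)$ of the walk, let $j\ge0$ be least with $4^jR_f\ge2^{20}R$. Then $4^jR_f\le2^{22}R$, and both $u$ and $v$ lie in $B(a,4^jR_f)$. Hence
\[
|(z_a-z_b)^\top\Delta(x)(z_u-z_v)|\le2\eta\,(4^jR_f)^{3/4}R_f^{1/4}\le2^{18}\eta R^{3/4}R_f^{1/4}.
\]
The vector $z_u-z_v$ is a signed sum of the vectors $z_a-z_b$ over the steps. Adding the bounds and using $\sum_fR_f^{1/4}\le32R^{1/4}$ finishes the proof.
\end{proof}

A bound of the next type appears in~\cite{JRT}. We derive it from Theorem~\ref{thm:kls} by the covering argument of~\cite{LSV}.

\begin{lemma}\label{lem:op}
$\gamma(K_{\mathrm{op}})\ge e^{-3|F|}$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:kls}, the translates of $K_{\mathrm{op}}\cap[-1,1]^F$ by the points of $\{0,1\}^F$ cover $[0,1]^F$. So this set has volume at least $2^{-|F|}$. The Gaussian density on it is at least $(2\pi e)^{-|F|/2}$, and $2\sqrt{2\pi e}<e^3$.
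\end{proof}

We now fix the constants. Let $\alpha=2C_0\beta+4$, let $C_1=C_1(\alpha)$ be as in Theorem~\ref{thm:rr}, and put $C_2=2^{24}C_1+16C_1^2$ and $C=(64C_2)^2$. Algorithm~\ref{alg:sparsify} constructs the sparsifier.

\begin{algorithm}
\caption{The resistance sparsification algorithm}\label{alg:sparsify}
\begin{algorithmic}[1]
\While{the current graph has $m>Cn/\epsilon$ edges}
\State Form $F$, $K_{\mathrm{res}}$ and $K_{\mathrm{op}}$ for the current graph.
\State Let $W=\{x\in\R^F:\sum_{e\in F,\,e\ni u}w_ex_e=0\text{ for all }u\in V\}$.
\State Find $x\in C_1(K_{\mathrm{res}}\cap K_{\mathrm{op}})\cap W\cap[-1,1]^F$ with at least $|F|/8$ coordinates equal to $-1$.
\State Replace $w_e$ by $(1+x_e)w_e$ for $e\in F$, and delete the edges of weight zero.
\EndWhile
\State Output the current graph.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
Under the hypothesis of Theorem~\ref{thm:reduction}, each round can be carried out. It turns a connected graph $G$ with $m$ edges into a connected graph $G'$ with at most $15m/16$ edges and the same weighted degrees. Moreover, for all $u,v$,
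\begin{gather*}
|R_{G'}(u,v)-R_G(u,v)|\le C_2\frac nm R_G(u,v),\\
\bigl(1-C_2\sqrt{n/m}\bigr)L_G\preceq L_{G'}\preceq\bigl(1+C_2\sqrt{n/m}\bigr)L_G .
\end{gather*}
\end{lemma}
\begin{proof}
Since $m\le2|F|$, Lemmas~\ref{lem:res} and~\ref{lem:op} and Theorem~\ref{thm:gci} give
\begin{equation}\label{eq:measure}
\gamma(K_{\mathrm{res}}\cap K_{\mathrm{op}})\ge e^{-(\alpha-1)|F|}.
\end{equation}
The codimension of $W$ is at most $n\le|F|/4$. So Theorem~\ref{thm:rr} gives a point $x$ with at least $|F|/4$ coordinates in $\{-1,1\}$. After replacing $x$ by $-x$ if necessary, at least $|F|/8\ge m/16$ coordinates equal $-1$. The new weights are nonnegative, and the degrees are unchanged because $x\in W$.

Write $\Delta=\Delta(x)$. We have $L_{G'}=L^{1/2}(I+\Delta)L^{1/2}$ and
$\|\Delta\|\le2C_1\sqrt\eta\le C_2\sqrt{n/m}\le\frac12$.
This proves the spectral bound and shows that $G'$ is connected. Finally, with $y=z_u-z_v$,
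\[
R_{G'}(u,v)=y^\top(I+\Delta)^{-1}y=|y|^2-y^\top\Delta y+y^\top\Delta(I+\Delta)^{-1}\Delta y .
\]
The second term has absolute value at most $2^{23}C_1\eta|y|^2$. The third lies between $0$ and $2\|\Delta\|^2|y|^2\le8C_1^2\eta|y|^2$. The two bounds add up to $C_2(n/m)|y|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $m_t$ be the number of edges at the start of round $t$. Each $m_t$ exceeds $Cn/\epsilon$, and $m_{t+1}\le15m_t/16$. Summing geometric series backwards from the last round, we get
\begin{equation}\label{eq:sums}
\sum_tC_2\frac n{m_t}\le\frac{16C_2\epsilon}C\le\frac\epsilon2,\qquad
\sum_tC_2\sqrt{\frac n{m_t}}\le32C_2\sqrt{\frac\epsilon C}=\frac{\sqrt\epsilon}2 .
\end{equation}
If nonnegative numbers $a_t$ have sum $s\le1$, then $\prod_t(1-a_t)\ge1-s$ and $\prod_t(1+a_t)\le e^s\le1+2s$. The theorem now follows from Lemma~\ref{lem:round}.
\end{proof}

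\section{Decomposing Resistance Metrics}\label{sec:padded}

In this section, we prove Theorem~\ref{thm:padded}. We first compute the expected Green function under proportional volume sampling. We then choose the hard-core parameter, and use it to build the partition and the skeleton.

\subsection{Proportional Volume Sampling of Grounded Vertices}

Given a nonzero $\lambda\in\R_+^V$, let $\cS$ be a random subset of $V$ with
\[
\Pr[\cS=S]\propto\lambda^S\det L[V\setminus S].
\]
The empty set has probability zero. For $s\in S$, Jacobi's identity shows that $\det L[V\setminus S]/\det L[V\setminus\{s\}]$ is the Gram determinant of the vectors $z_t-z_s$, $t\in S\setminus\{s\}$. The denominator does not depend on $s$, by the matrix-tree theorem. So this is proportional volume sampling of the points $z_u$, in affine form, with the hard-core measure of parameter $\lambda$.

Put $\Lambda=\diag(\lambda)$ and $M=(L+\Lambda)^{-1}$. The inverse exists because $G$ is connected and $\lambda\neq0$.

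\begin{lemma}\label{lem:sampling}
We have $M=\E[\Gamma_{\cS}]+\kappa\one\one^\top$ for some $\kappa>0$. Moreover, for all $u,v,s\in V$,
\begin{gather}
0\le M_{uv}\le M_{uu}\le M_{uv}+R(u,v),\label{eq:M1}\\
M_{vs}M_{uu}\ge M_{vu}M_{us}.\label{eq:M2}
\end{gather}
\end{lemma}
\begin{proof}
For every $V\times V$ matrix $X$, multilinearity gives $\det(X+\Lambda)=\sum_S\lambda^S\det X[V\setminus S]$. Differentiating with respect to the entries of $X$, we get
\begin{equation}\label{eq:adj}
\adj(X+\Lambda)=\sum_S\lambda^S\adj X[V\setminus S],
\end{equation}
where each adjugate is extended by zeros.

Take $X=L$. A nonempty $S$ contributes $\lambda^S\det L[V\setminus S]\cdot\Gamma_S$. The empty set contributes $\adj L$, which is a positive multiple of $\one\one^\top$. Dividing by $\det(L+\Lambda)$ gives the formula for $M$. The inequalities \eqref{eq:green} are preserved by averaging and by adding $\kappa$ to every entry, so \eqref{eq:M1} follows.

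Next apply \eqref{eq:adj} on the index set $V\setminus\{u\}$, with $X=L[V\setminus\{u\}]$. It expresses the inverse of $(L+\Lambda)[V\setminus\{u\}]$, extended by zeros, as a convex combination of the matrices $\Gamma_{S\cup\{u\}}$. Its entries are therefore nonnegative. By the Schur complement formula, its $(v,s)$ entry is $M_{vs}-M_{vu}M_{us}/M_{uu}$. This proves \eqref{eq:M2}.
\end{proof}

\subsection{Choosing the Hard-Core Measure}

Fix a root $o\in V$ and a scale $r>0$. We call a nonempty set $A\subseteq V$ a \emph{layer} if $|R(o,u)-R(o,v)|\le r$ for all $u,v\in A$. For a layer $A$, we choose $\lambda$ by the convex program
\begin{equation}\label{eq:CP}
\max\Bigl\{\log\det(L+\Lambda)-4r\sum_{s\in A}\lambda_s\ :\ \lambda\ge0,\ \lambda_s=0\text{ for }s\notin A\Bigr\}.
\end{equation}
The objective is continuous away from $\lambda=0$. It tends to $-\infty$ both as $\lambda\to0$ and as $|\lambda|\to\infty$. So the maximum is attained at some $\lambda\ne0$, and the first-order conditions read
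\begin{equation}\label{eq:KKT}
M_{uu}\le4r\quad\text{for all }u\in A,\qquad M_{ss}=4r\quad\text{whenever }\lambda_s>0 .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $\lambda$ be optimal for \eqref{eq:CP}, and put $h_u(s)=M_{us}\lambda_s$ for $u,s\in A$. Then each $h_u$ is a probability distribution on $A$, and for all $u,v,s\in A$,
\[
\sum_{s'\in A}h_u(s')R(u,s')\le9r,\qquad h_v(s)\ge\Bigl(1-\frac{R(u,v)}r\Bigr)h_u(s).
\]
\end{lemma}
\begin{proof}
Since $(L+\Lambda)\one=\lambda$, we have $M\lambda=\one$. Together with \eqref{eq:M1}, this shows that $h_u$ is a probability distribution.

Let $\phi=R(u,\cdot)-R(o,\cdot)$. From $M\Lambda=I-ML$ and \eqref{eq:harmonic},
\[
\sum_sh_u(s)\phi(s)=\phi(u)-(ML\phi)(u)=-R(o,u)+2M_{uu}-2M_{uo}.
\]
We rearrange, and use that $A$ is a layer and that $M_{uo}\ge0$:
\begin{equation}\label{eq:local}
\sum_sh_u(s)R(u,s)\le\sum_sh_u(s)\bigl(R(o,s)-R(o,u)\bigr)+2M_{uu}\le r+2M_{uu}.
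\end{equation}
By \eqref{eq:KKT}, the right hand side is at most $9r$.

If $h_u(s)>0$, then $\lambda_s>0$. So \eqref{eq:KKT} and \eqref{eq:M1} give
\[
4r=M_{ss}\le M_{us}+R(u,s)\le M_{uu}+R(u,s).
\]
Averaging over $s\sim h_u$ and applying \eqref{eq:local}, we find $4r\le r+3M_{uu}$. Thus $M_{uu}\ge r$. Finally, by \eqref{eq:M2} and \eqref{eq:M1},
\[
M_{vs}\ge\frac{M_{uv}}{M_{uu}}M_{us}\ge\Bigl(1-\frac{R(u,v)}{M_{uu}}\Bigr)M_{us}\ge\Bigl(1-\frac{R(u,v)}r\Bigr)M_{us}.
\]
Multiplying by $\lambda_s$ completes the proof.
\end{proof}

\subsection{Padded Decomposition}

Algorithm~\ref{alg:partition} cuts $V$ into layers, truncates the distributions $h_u$, and samples from them with shared randomness.

\begin{algorithm}
\caption{Random partition of a resistance metric}\label{alg:partition}
\begin{algorithmic}[1]
\State Let $r=D/36$, fix $o\in V$, and pick $\sigma$ uniformly in $[0,r)$.
\For{each nonempty layer $A=\{u:kr\le R(o,u)-\sigma<(k+1)r\}$, $k\in\mathbb Z$}
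\State Solve \eqref{eq:CP}, and form the distributions $h_u$ of Lemma~\ref{lem:kernel}.
\State For $u,s\in A$, put $p_u(s)=h_u(s)\max\{0,\,1-R(u,s)/(18r)\}$.
\State Draw independent exponential random variables $Z_s$ of mean $1$, for $s\in A$.
\State Assign each $u\in A$ to the center $s$ that minimizes $Z_s/p_u(s)$, where $Z_s/0=\infty$.
\EndFor
\State Output the partition of $V$ according to the assigned centers.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:partition}
Every part produced by Algorithm~\ref{alg:partition} has diameter at most $D$. Each ball $B(u,\rho)$ lies in one part with probability at least $1-504\rho/D$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:kernel}, $\sum_sp_u(s)\ge1-\frac{9r}{18r}=\frac12$. So each vertex is assigned to a center within distance $18r$, and the parts have diameter at most $36r=D$.

Let $t=\rho/r$. We may assume $t\le\frac12$, since otherwise the probability bound is trivial. The values of $R(o,\cdot)$ on $B=B(u,\rho)$ lie in an interval of length $2\rho$. So $B$ meets more than one layer with probability at most $2t$.

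Condition on a value of $\sigma$ for which $B$ lies in one layer $A$. For $v\in B$, Lemma~\ref{lem:kernel} applied in both directions gives
\[
(1-t)h_u\le h_v\le\frac{h_u}{1-t}\le(1+2t)h_u .
\]
The truncation factors for $u$ and $v$ lie in $[0,1]$ and differ by at most $t/18$. Hence $|p_v(s)-p_u(s)|\le3t\,h_u(s)$. Define $p^-(s)=\min_{v\in B}p_v(s)$ and $p^+(s)=\max_{v\in B}p_v(s)$. Then
\[
\sum_s\bigl(p^+(s)-p^-(s)\bigr)\le6t,\qquad\sum_sp^+(s)\ge\tfrac12 .
\]

For $s$ with $p^-(s)>0$, consider the event that $Z_s/p^-(s)<Z_{s'}/p^+(s')$ for all $s'\neq s$. On this event all of $B$ is assigned to $s$, so these events are disjoint. The event for $s$ has probability
\[
\frac{p^-(s)}{p^-(s)+\sum_{s'\ne s}p^+(s')}\ge\frac{p^-(s)}{\sum_{s'}p^+(s')}.
\]
Summing over $s$, the ball lies in one part with conditional probability at least $1-12t$. The total failure probability is at most $14t=504\rho/D$.
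\end{proof}

\subsection{Skeletons of Linear Size}

We first connect the pairs at a single scale.

\begin{lemma}\label{lem:cover}
For every $X\subseteq V$ and $\rho>0$, there is a set of at most $2|X|$ pairs, each of resistance at most $1008\rho$, with the following property. Any two points of $X$ at distance at most $\rho$ are joined by a walk that uses at most two of these pairs.
\end{lemma}
\begin{proof}
Start with $Y=X$, and repeat the following step until $Y$ is empty. By Lemma~\ref{lem:partition} with $D=1008\rho$ and averaging, there is a partition in which at least half of the points $u\in Y$ have $B(u,\rho)$ inside one part. For each part that meets $Y$, add the pairs of a spanning star on its intersection with $Y$. Then delete from $Y$ all points whose ball lies inside one part.

A step adds at most $|Y|$ pairs and at least halves $|Y|$, so at most $2|X|$ pairs are added. Given $u,v\in X$ with $R(u,v)\le\rho$, consider the first step that deletes one of them. Both belong to $Y$ at that step and lie in the same part. So they lie in a common star.
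\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padded}]
The first statement is Lemma~\ref{lem:partition}. To build the skeleton, scale the weights so that all nonzero distances are at least $1$. Let $N_0=V$. For $i\ge1$, let $N_i$ be a maximal subset of $N_{i-1}$ whose pairwise distances are at least $2^i$. Each point of $N_{i-1}\setminus N_i$ has a parent in $N_i$ at distance less than $2^i$. We put these child--parent pairs in $P$; there are $n-1$ of them.

Let $X_i$ consist of the points of $N_i$ that have another point of $N_i$ at distance less than $2^{i+3}$. Map each point of $X_i\cap N_{i+4}$ to such a neighbor. Distances in $N_{i+4}$ are at least $2^{i+4}$, so the map is injective and its image lies in $N_i\setminus N_{i+4}$. Therefore
\[
|X_i|\le2|N_i\setminus N_{i+4}|,\qquad\text{and so}\qquad\sum_{i\ge0}|X_i|\le8n .
\]
For each $i$, add to $P$ the pairs given by Lemma~\ref{lem:cover} for $X_i$ and $\rho=2^{i+3}$. In total, $|P|\le17n$.

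Fix $u\ne v$, and choose $i\ge0$ with $2^i\le R(u,v)<2^{i+1}$. Following parents from $u$ and $v$, we reach $u',v'\in N_i$ with $R(u,u'),R(v,v')<2^{i+1}$. Thus $R(u',v')<2^{i+3}$. Either $u'=v'$, or both points lie in $X_i$ and are joined by at most two pairs of resistance at most $8064\cdot2^i$. The steps $f$ of the resulting walk from $u$ to $v$ satisfy
\[
\sum_fR_f^{1/4}\le2\sum_{j=1}^i2^{j/4}+2(8064\cdot2^i)^{1/4}\le(12.6+19)\,2^{i/4}\le32R(u,v)^{1/4}.\qedhere
\]
\end{proof}

\section{Generalization to Spectral Sketches}\label{sec:sketch}

In this section, we show that one more constraint in each round of Algorithm~\ref{alg:sparsify} gives a sketch of the quadratic form. The constants are those of Section~\ref{sec:reduction}, with $\beta=17$.

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
The weight vectors of the graphs satisfying the conclusion of Theorem~\ref{thm:main} form a compact set. So does $\Phi=\{\phi\perp\one:\phi^\top L_G\phi=1\}$. By the minimax theorem for continuous payoffs on compact sets, it suffices to prove the following. For every probability measure $\nu$ on $\Phi$, one of these graphs $H$ has $\E_{\phi\sim\nu}(\phi^\top L_H\phi-1)^2\le\epsilon^2$.

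Consider a round with current Laplacian $L$, and put $y=L^{1/2}\phi$. The spectral bounds for the earlier rounds give $|y|^2\le2$. The round changes $\phi^\top L\phi$ by $y^\top\Delta(x)y$.

Let $Q$ be the $F\times F$ matrix with entries $\langle v_e,v_{e'}\rangle^2$. Then $x^\top Qx$ is the squared Frobenius norm of $\Delta(x)$, and $\tr Q\le\eta^2|F|$. Let $W'$ be spanned by the eigenvectors of $Q$ with eigenvalue at most $4\eta^2$. It has codimension at most $|F|/4$. Let $\Pi$ be the orthogonal projection onto $W'$. The linear functional $x\mapsto y^\top\Delta(\Pi x)y$ has norm at most $2\eta|y|^2\le4\eta$. By Markov's inequality, the closed symmetric convex set
\[
K'=\bigl\{x\in\R^F:\ \E_{\phi\sim\nu}(y^\top\Delta(\Pi x)y)^2\le32\eta^2\bigr\}
\]
has $\gamma(K')\ge\frac12\ge e^{-|F|}$.

By \eqref{eq:measure} and Theorem~\ref{thm:gci}, we may apply Theorem~\ref{thm:rr} to the set $K_{\mathrm{res}}\cap K_{\mathrm{op}}\cap K'$ and the subspace $W\cap W'$, whose dimension is at least $|F|/2$. All conclusions of Lemma~\ref{lem:round} still hold. Since $\Pi x=x$, the change in $\phi^\top L\phi$ has $L_2(\nu)$ norm at most $\sqrt{32}\,C_1\eta\le C_2n/m$. By the triangle inequality and \eqref{eq:sums}, the total change has $L_2(\nu)$ norm at most $\epsilon$.
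\end{proof}

\section{Lower Bound}\label{sec:lower}

In this section, we show that a graph whose resistances are all nearly equal must have large minimum degree.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $H$ be an $\epsilon$-resistance sparsifier of $K_n$. After scaling its weights $w$, we have $R_H(a,b)\in[1-\epsilon,1+\epsilon]$ for all $a\ne b$.

Let $u$ be a vertex with fewer than $n-1$ neighbors, and let $b\ne u$ be a vertex not adjacent to $u$. For each neighbor $v$ of $u$, put $p_v=w_{uv}/\sum_{v'}w_{uv'}$. Fix a neighbor $a$, and let $\phi=R_H(b,\cdot)-R_H(a,\cdot)$. By \eqref{eq:harmonic} for $H$, we have $\phi(u)=\sum_vp_v\phi(v)$.

Now $\phi(u)\le2\epsilon$ and $\phi(a)\ge1-\epsilon$. Every other neighbor $v$ differs from both $a$ and $b$, so $\phi(v)\ge-2\epsilon$. Therefore
\[
p_a(1-\epsilon)-2\epsilon(1-p_a)\le2\epsilon,
\]
which gives $p_a\le4\epsilon$. This holds for every neighbor $a$, and the $p_a$ sum to $1$. So $u$ has at least $1/(4\epsilon)$ neighbors.

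It follows that $H$ has $\Omega(\min\{n^2,n/\epsilon\})$ edges. The matching upper bound comes from Theorem~\ref{thm:main}, or from keeping all edges of the input graph.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AALO} V.~L. Alev, N. Anari, L.~C. Lau, and S. Oveis Gharan. Graph clustering using effective resistance. In \emph{ITCS}, 2018.

\bibitem{ACKQWZ} A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D.~P. Woodruff, and Q. Zhang. On sketching quadratic forms. In \emph{ITCS}, 2016.

\bibitem{AG} L. Avena and A. Gaudilli\`ere. Two applications of random spanning forests. \emph{J. Theoret. Probab.}, 31, 2018.

\bibitem{AP} B. Awerbuch and D. Peleg. Sparse partitions. In \emph{FOCS}, 1990.

\bibitem{Bartal} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem{BSS} J. Batson, D.~A. Spielman, and N. Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41, 2012.

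\bibitem{BNS} N. Buchbinder, J. Naor, and R. Schwartz. Simplex partitioning via exponential clocks and the multiway cut problem. In \emph{STOC}, 2013.

\bibitem{CS} P. Chebotarev and E. Shamis. The matrix-forest theorem and measuring relations in small social groups. \emph{Autom. Remote Control}, 58, 1997.

\bibitem{CGPSSW} T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, and J. Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. In \emph{FOCS}, 2018.

\bibitem{DKW} M. Dinitz, R. Krauthgamer, and T. Wagner. Towards resistance sparsifiers. In \emph{APPROX/RANDOM}, 2015.

\bibitem{Fiedler} M. Fiedler. \emph{Matrices and Graphs in Geometry}. Cambridge University Press, 2011.

\bibitem{HM} S. Har-Peled and M. Mendel. Fast construction of nets in low-dimensional metrics and their applications. \emph{SIAM J. Comput.}, 35, 2006.

\bibitem{JRT} A. Jambulapati, V. Reis, and K. Tian. Linear-sized sparsifiers via near-linear time discrepancy theory. In \emph{SODA}, 2024.

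\bibitem{JSSTZ} A. Jambulapati, S. Sachdeva, A. Sidford, K. Tian, and Y. Zhao. Eulerian graph sparsification by effective resistance decomposition. In \emph{SODA}, 2025.

\bibitem{JS} A. Jambulapati and A. Sidford. Efficient $\widetilde O(n/\epsilon)$ spectral sketches for the Laplacian and its pseudoinverse. In \emph{SODA}, 2018.

\bibitem{KPR} P. Klein, S. Plotkin, and S. Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.

\bibitem{KLS} R. Kyng, K. Luh, and Z. Song. Four deviations suffice for rank 1 matrices. \emph{Adv. Math.}, 375, 2020. arXiv:1901.06731.

\bibitem{LM} R. Lata{\l}a and D. Matlak. Royen's proof of the Gaussian correlation inequality. In \emph{Geometric Aspects of Functional Analysis}, Springer, 2017.

\bibitem{LWZ} L.~C. Lau, R. Wang, and H. Zhou. Spectral sparsification by deterministic discrepancy walk. In \emph{SOSA}, 2025.

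\bibitem{LSV} L. Lov\'asz, J. Spencer, and K. Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.}, 7, 1986.

\bibitem{LP} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{NST} A. Nikolov, M. Singh, and U. Tantipongpipat. Proportional volume sampling and approximation algorithms for $A$-optimal design. In \emph{SODA}, 2019. arXiv:1802.08318.

\bibitem{RR20} V. Reis and T. Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. In \emph{SODA}, 2020.

\bibitem{RR23} V. Reis and T. Rothvoss. Vector balancing in Lebesgue spaces. \emph{Random Structures Algorithms}, 62, 2023.

\bibitem{Royen} T. Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. \emph{Far East J. Theor. Stat.}, 48, 2014.

\bibitem{Talagrand} M. Talagrand. New Gaussian estimates for enlarged balls. \emph{Geom. Funct. Anal.}, 3, 1993.

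\end{thebibliography}
\end{document}
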